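\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eqdef}{\stackrel{\rm def}{=}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\pf}[1]{\noindent{\bf #1}\quad}
\newcommand{\ef}{\hfill$\blacksquare$\vskip 3mm}
\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{col}{Corollary}[section]
\numberwithin{equation}{section}

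\begin{document}

\title{On the density of global smooth solutions\\ of the 3-D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth, divergence free vector field on $\R^3$ coincides, on any prescribed ball, with a compactly supported initial datum for which the unforced Navier-Stokes equations have a global smooth solution. No smallness, oscillation or symmetry is assumed. Moreover every smooth finite energy solution, whether it blows up or not, is on its whole interval of existence a local limit of global smooth solutions of finite energy. Thus any singularity can be averted, arbitrarily shortly before it forms, by changing the initial datum arbitrarily far away. The change raises the maximum of the initial vorticity by an arbitrarily small amount.
\end{abstract}

\section{Introduction}

This paper is concerned with the size of the set of initial data for which the incompressible Navier-Stokes system in $\R^3$ has a global smooth solution. With unit viscosity and no external force, the velocity $u$ and the pressure $p$ satisfy
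\[
(NS)\ \left\{
\begin{array}{c}
\partial_t u+u\cdot\nabla u-\Delta u=-\nabla p\\
\dive u=0\\
u_{|t=0}=u_0.
\end{array}\right.
\]
Let $H^\infty$ be the intersection of the Sobolev spaces $H^N$. A divergence free field $u_0\in H^\infty(\R^3)$ generates a unique maximal solution in $C([0,T^\star(u_0)[;H^\infty)$, and we set
\[
\cG\eqdef\big\{u_0\in H^\infty(\R^3)\ \big/\ \dive u_0=0\ \hbox{ and }\ T^\star(u_0)=+\infty\big\}.
\]

Small data belong to $\cG$, in a sense which has been weakened from J.~Leray~\cite{leray} to H.~Fujita and T.~Kato~\cite{fk}, T.~Kato~\cite{kato}, and H.~Koch and D.~Tataru~\cite{kt}. The set of global data is open and connected in the usual scale invariant topologies~\cite{gip}. In~\cite{cg}, J.-Y.~Chemin and I.~Gallagher replaced the smallness of the datum by that of a nonlinear expression, and obtained periodic global solutions which are large in all scale invariant norms. That work was extended to $\R^3$ in~\cite{cg2}. Other known families consist of almost two dimensional flows~\cite{rs,iftimie}, rapidly rotating flows~\cite{bmn}, flows varying slowly in one direction~\cite{cg3,cgp}, sums of such flows with data already known to be global~\cite{cgz}, and localized Beltrami fields~\cite{cl}. In all these results largeness is paid for by a special structure. They leave open a basic question: can an element of $\cG$ look like an \emph{arbitrary} vector field on a given bounded region?

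Recent work makes this question more pressing. Blow up with a smooth force has been obtained in~\cite{openai} (see also~\cite{leiren}), and L.~Alp\"oge and T.~Buckmaster have announced blow up without force~\cite{ab}. So one no longer expects $\cG$ to contain all data. We use none of these results. In another direction, the inverse cascades of~\cite{palasek} give global solutions with arbitrary norm growth from highly oscillating data. The weak solutions of~\cite{cdp} are smooth except at one time, and those of~\cite{ch}, issued from rough data, are smooth for all positive times. These two constructions do not concern the life span of the classical solution. Finally, if one may apply a \emph{force} in some part of the fluid, singularities can be avoided by the methods of control theory~\cite{coron,fi}.

Our first result answers the above question, for the unforced system and its unique classical solution.

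\begin{theo}\label{thext}
{\sl Let $u_0$ be any smooth, divergence free vector field on $\R^3$, and let $B$ be any ball. There is a divergence free field $v_0\in C_c^\infty(\R^3)$ such that
\[
v_0=u_0\ \hbox{ on } B\qquad\hbox{and}\qquad T^\star(v_0)=+\infty .
\]}
\end{theo}

One might suspect that the part of $v_0$ outside $B$ destroys the flow in $B$ at once, through the pressure. Our main result shows that the original flow can be kept for as long as one wishes within its life span.

\begin{theo}\label{thmain}
{\sl Let $u_0\in H^\infty(\R^3)$ be divergence free, let $u$ be the associated solution of $(NS)$, and let $0<T<T^\star(u_0)$. For any ball $B$, any integer $N_0\geq0$ and any $\e>0$, there is a divergence free field $v_0\in C_c^\infty(\R^3)$ which generates a global smooth solution $v$ of $(NS)$ and satisfies
\begin{gather}
v_0=u_0\quad\hbox{on } B,\label{main1}\\
\sup_{0\le t\le T}\|v(t)-u(t)\|_{C^{N_0}(B)}\le\e,\label{main2}\\
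\|\curl v_0\|_{L^\infty(\R^3)}\le\|\curl u_0\|_{L^\infty(\R^3)}+\e.\label{main3}
\end{gather}
The same holds with $v_0$ smooth and $2\pi L$-periodic in the three variables, for some integer $L$, instead of compactly supported.}
\end{theo}

\noindent{\bf Remarks}

\noindent 1) By Theorem~\ref{thext}, $\cG$ is dense among divergence free fields in $C^\infty(\R^3)$, hence in $L^2_{loc}$ and in every $H^s_{loc}$. By \eqref{main1} and \eqref{main3}, it is dense among $H^\infty$ data for the norm $\|\varrho\curl u_0\|_{L^\infty}$, where $\varrho$ is any bounded positive weight tending to zero at infinity, however slowly.

\medskip\noindent 2) No condition on the restriction of the datum to a bounded set can imply blow up. More strongly, if $u$ blows up at time $T^\star$, there are global solutions with compactly supported data which converge to $u$, with all their space derivatives, locally uniformly on $[0,T^\star[\times\R^3$. Nothing is assumed about the nature or the stability of the singularity.

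\medskip\noindent 3) By scaling, the theorems hold for any viscosity. Together with the inviscid limit~\cite{kato72}, they show that every solution of the Euler equations in $C([0,T];H^\infty(\R^3))$ is a local limit of \emph{global} smooth Navier-Stokes flows with vanishing viscosity.

\medskip\noindent 4) We give no bound on the energy or the support of $v_0$. We do not prove that $\cG$ is dense in $L^2(\R^3)$ or in $\dot H^{\frac12}(\R^3)$, and the latter would be false if there were a blow up stable in that space.

\bigskip

Let us describe the proof. Let $D\eqdef{\rm diag}(1,-1,0)$. Looking for solutions of the form $S(t)Dx+u$, where $S$ is a scalar function of time, leads to the strained system
\[
(NS_S)\ \left\{
\begin{array}{c}
\partial_t u+S(t)\,(Dx\cdot\nabla u+Du)+u\cdot\nabla u-\Delta u=-\nabla p\\
\dive u=0.
\end{array}\right.
\]
After adding remote copies of the datum, we may assume that it is periodic in $x_3$ and symmetric with respect to the coordinate planes. A short and strong pulse of $S$ just after time $T$ then flattens the flow into a sheet, which the viscosity destroys. Large potential flows are used in a comparable way in J.-M.~Coron's return method~\cite{coron}, and an imposed strain prevents chemotactic blow up in~\cite{ht}.

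The field $S(t)Dx$ has infinite energy and is driven from infinity. The real problem is to have it produced by a free flow of finite energy which itself never becomes singular. We use nested planar Taylor vortices. Each of them has a very small vorticity, is very much larger than the preceding one, and is deformed by all the larger ones. Their strains add up at the origin, and we show that the sum can be given essentially any time history. Exact waves on a linear flow go back to Kelvin and to~\cite{cc}, and they were iterated in~\cite{fh}. The accumulation of strain over many scales is familiar from~\cite{bc,ks,bl,cmz}, where it serves to create growth or singularities.

Each of these vortices has an enormous Reynolds number, so general perturbation arguments, which lose an exponential of that number, do not apply. Two facts replace them. As in the theory of thin domains~\cite{rs}, the modes which depend on $x_3$ are damped as long as the planar flow has a small gradient. Furthermore, the Taylor vortex is the lowest symmetric mode of its periodic box. The energy-enstrophy argument of~\cite{arnold,marchioro} then applies, and we show that it survives the deformation of the box, with constants independent of its size. To pass from one scale to the next, and at the end to $\R^3$, we cut off periodic solutions by a slow modulation along a path of global data which joins them to zero.

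Section~\ref{sbasic} gathers basic estimates on $(NS_S)$, and Section~\ref{splanar} contains the stability result. The pulse is studied in Section~\ref{spulse} and synthesized in Section~\ref{staylor}. Section~\ref{sloc} deals with the cut off, and the theorems are proved in Section~\ref{send}.

\section{Notation and basic estimates on the strained system}\label{sbasic}

A \emph{strain} is a bounded continuous function $S:\R^+\to\R$. We write
\[
\mu(t)\eqdef\int_0^tS(t')\,dt'\quad\hbox{and}\quad\Gamma(t)\eqdef\exp\int_0^t|S(t')|\,dt'.
\]
For $s>0$, we denote by $\cS_s$ the set of strains tending to $s$ at infinity. It is complete for the uniform distance.

A \emph{domain} $\Omega$ is a product of three factors, each of which is $\R$ or a circle of length at least $2\pi$. Functions on $\Omega$ are also seen as functions on $\R^3$. With $\T=\R/2\pi\Z$, we mainly use $\R^3$, the slab $\Sigma\eqdef\R^2\times\T$, and the \emph{boxes}
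\[
(\R/2\pi r_1\Z)\times(\R/2\pi r_2\Z)\times\T .
\]
We write $x_h=(x_1,x_2)$ and $\nabla^\perp=(\partial_2,-\partial_1,0)$, and $\PP$ is the Leray projector. A vector field is \emph{symmetric} if $u(Jx)=Ju(x)$ for the eight matrices $J={\rm diag}(\pm1,\pm1,\pm1)$.

Let us set $u^\flat(t,y)\eqdef u(t,e^{\mu(t)D}y)$ and $\nabla_t\eqdef e^{-\mu(t)D}\nabla_y$, and let $\dive_t$, $\curl_t$, $\Delta_t$ be the operators built on $\nabla_t$. Then $(NS_S)$ becomes
\begin{equation}\label{moving}
\partial_tu^\flat+SDu^\flat+\dive_t(u^\flat\otimes u^\flat)-\Delta_tu^\flat=-\nabla_tp^\flat,\qquad\dive_tu^\flat=0,
\end{equation}
and the pressure is given by
\begin{equation}\label{pressure}
-\Delta_tp^\flat=\dive_t\big(2SDu^\flat+\dive_t(u^\flat\otimes u^\flat)\big).
\end{equation}
A \emph{solution on $\Omega$} is a solution for which $p^\flat$ is defined on $\Omega$ and $u^\flat$ is $C^1$ in time with values in $H^\infty(\Omega)$. The field $u(t)$ thus lives on $\Omega_t\eqdef e^{\mu(t)D}\Omega$, and its norms are taken there. Notice that $\Sigma_t=\Sigma$. The lowest horizontal wave numbers of a box at time $t$ are
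\[
k_1(t)=e^{-\mu(t)}/r_1\quad\hbox{and}\quad k_2(t)=e^{\mu(t)}/r_2 .
\]

Assume that $\dive_tv=0$ and $\partial_tv+SDv-\Delta_tv+\nabla_tq=f+\dive_tH$. Set $\xi(t)=e^{-\mu(t)D}\xi$. Taking the Fourier transform and the scalar product with $\wh v(t,\xi)$ eliminates $q$, and gives
\begin{equation}\label{duhamel}
|\wh v(t,\xi)|\le K(t,t_0,\xi)|\wh v(t_0,\xi)|+\int_{t_0}^tK(t,t',\xi)\big(|\wh f(t',\xi)|+|\xi(t')||\wh H(t',\xi)|\big)dt',
\end{equation}
where
\[
K(t,t',\xi)\eqdef\frac{\Gamma(t)}{\Gamma(t')}\exp\Big(-\int_{t'}^t|\xi(\tau)|^2d\tau\Big).
\]
Since $|\xi(\tau)|\ge c|\xi(t')|$ for $t'\le\tau\le t'+1$, we have, with $\varpi(\tau)\eqdef1+\tau^{-\frac12}$ and a constant depending only on $\sup|S|$,
\begin{equation}\label{kernel}
(1+|\xi(t')|)K(t,t',\xi)\le C\varpi(t-t')\frac{\Gamma(t)}{\Gamma(t')}\exp\Big(-\frac34\int_{t'}^t|\xi(\tau)|^2d\tau\Big).
\end{equation}
On bounded time intervals, the linear part of \eqref{moving} is therefore a Fourier multiplier with the smoothing properties of the heat flow, and the classical local theory applies unchanged. Any divergence free $u_0\in H^\infty(\Omega)$ generates a unique maximal solution. It depends smoothly on $u_0$, and it is symmetric if $u_0$ is. If its life span is finite, then $\|u(t)\|_{L^\infty}$ and $\|\nabla u(t)\|_{L^2}$ are both unbounded.

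We shall use the following form of Gronwall's lemma.

\begin{lemma}\label{gronwall}
{\sl Let $X$ and $\alpha$ be nonnegative functions on an interval starting at $0$, with $X$ locally bounded and $\|\alpha\|_{L^1}+\|\alpha\|_{L^\infty}\le M$. If
\[
X(t)\le X_0+\int_0^t\varpi(t-t')\alpha(t')X(t')\,dt',
\]
then $X\le C(M)X_0$.}
\end{lemma}

\pf{Proof of Lemma~\ref{gronwall}} If $\|\alpha\|_{L^1(I)}$ is small enough in terms of $M$, then $\int_{I\cap[0,t]}\varpi(t-t')\alpha(t')dt'\le\frac12$ for all $t$. The whole interval is the union of consecutive intervals $I_j$ of this kind, whose number depends only on $M$, and $\sup_{I_j}X\le2X_0+\sum_{i<j}\sup_{I_i}X$.\ef

We say that a divergence free field $V$, with the regularity of a solution, solves $(NS_S)$ \emph{with error $f$} if it satisfies the system, for some pressure, with $f$ added to the right-hand side. In the next lemma it is essential that only the gradient of $V$ appears.

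\begin{lemma}\label{stab}
{\sl Let $N\ge3$ and $M>0$. There is a constant $C$, independent of the domain, with the following property. Let $V$ solve $(NS_S)$ with error $f$ on $I=[t_0,t_1]$, and assume that
\[
t_1+\int_0^{t_1}|S|\,dt+\sup_{t\in I}\|\nabla V(t)\|_{W^{N,\infty}}\le M .
\]
If $u$ is a solution such that $\eta\eqdef\|u(t_0)-V(t_0)\|_{H^N}+\|f\|_{L^1(I;H^N)}\le C^{-1}$, then $u$ exists on $I$ and $\sup_I\|u-V\|_{H^N}\le C\eta$.}
\end{lemma}

\pf{Proof of Lemma~\ref{stab}} The difference $R=u-V$ satisfies
\[
\partial_tR+(SDx+V+R)\cdot\nabla R+SDR+R\cdot\nabla V-\Delta R+\nabla q=-f .
\]
The transport field is divergence free, so it enters the $H^N$ energy estimate only through commutators. The periods of $\Omega_t$ are at least $2\pi e^{-M}$, so the Sobolev constants are under control. Hence
\[
\frac d{dt}\|R\|_{H^N}\le C\big(|S|+M+\|R\|_{H^N}\big)\|R\|_{H^N}+\|f\|_{H^N},
\]
and the result follows by a continuity argument.\ef

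If $u$ solves $(NS_S)$, and $S'$ is another strain with primitive $\mu'$, then $V^\flat=e^{(\mu'-\mu)D}u^\flat$ defines a solution of $(NS_{S'})$ with an error $O(\|S-S'\|_{L^\infty})$ on $[0,T]$. So existence on $[0,T]$ is an open condition on $(S,u_0)$, and $u^\flat\in C([0,T];H^\infty)$ depends continuously on this pair.

\begin{lemma}\label{compact}
{\sl Let $\Omega$ be $\R^3$ or $\Sigma$. Consider a compact subset of $H^\infty(\Omega)$ consisting of data whose solutions of $(NS_S)$ exist on $[0,T]$. For any $N\geq3$ and $\eta>0$, there is a compact set $\mathcal K\subset\Omega$ with the following property. For each of these solutions $u$, there is a field $V$ which solves $(NS_S)$ with an error $f$, such that $V$, its pressure and $f$ are supported in $[0,T]\times\mathcal K$, and
\[
\sup_{[0,T]}\big(\|V-u\|_{H^{N+3}}+\|f\|_{H^N}\big)\le\eta .
\]}
\end{lemma}

\pf{Proof of Lemma~\ref{compact}} A field in $L^2(\Omega)$ whose curl and divergence vanish is zero. By orthogonality, curls of test fields are therefore dense in the divergence free subspace of $H^{N+3}(\Omega)$, and gradients of test functions are dense in the curl free subspace. Choose increasing sequences of finite dimensional spaces of such curls and gradients, with dense unions, and let $\Pi_n$ and $\Pi_n'$ be the orthogonal projections onto them.

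The field $z=e^{-\mu D}u^\flat$ satisfies $\dive_yz=0$. The fields $z$, $\partial_tz$ and $\nabla_yp^\flat$ range over compact sets, on which the projections converge uniformly to the identity. It suffices to take $V^\flat=e^{\mu D}\Pi_nz$ with $n$ large, together with the compactly supported pressure whose $y$-gradient is $\Pi_n'\nabla_yp^\flat$.\ef

\section{Global wellposedness near planar flows of small vorticity}\label{splanar}

In this section the domain is $\Sigma$ or a box, and all fields are symmetric. As in~\cite{cg}, we write $u=\overline u+\wt u$, where $\overline u$ is the average in $x_3$. By symmetry $\overline u=(w,0)$, and the vorticity $\omega\eqdef\partial_1w^2-\partial_2w^1$ is odd in $x_1$ and in $x_2$. On a box, $w$ has mean zero, and we denote by $|f|_N\eqdef\sum_\xi\langle\xi\rangle^N|\wh f(\xi)|$ the Wiener norms.

\begin{defi}
{\sl A symmetric datum is \emph{$S$-good} if the associated solution of $(NS_S)$ is global and satisfies
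\[
\liminf_{t\to\infty}\|\nabla u(t)\|_{L^2}=0\ \hbox{ on }\Sigma,\qquad\liminf_{t\to\infty}|u^\flat(t)|_0=0\ \hbox{ on a box}.
\]
A \emph{path} is a family $\bu=(u_0^\sigma)_{\sigma\in[0,1]}$ of symmetric, divergence free fields, which is smooth and compactly supported in $[0,1]\times\Omega$, and satisfies $u_0^0=0$. It is $S$-good if all the $u_0^\sigma$ are.}
\end{defi}

The point of the following proposition is that $\delta_0$ does not depend on the box.

\begin{prop}\label{planar}
{\sl There are absolute constants $\delta_0\in\,]0,10^{-2}]$ and $C$ with the following properties. Let $u$ be a symmetric solution of $(NS_S)$ on $[0,T_1]$, and assume that $0\le S\le\delta_0$ on $[T_1,+\infty[$.

{\rm(i)} If the domain is $\Sigma$ and if, for $p=2$ or $p=4$,
\[
\delta\eqdef\|\nabla\wt u(T_1)\|_{L^2}+\|\omega(T_1)\|_{L^p}\le\delta_0,
\]
then $u$ is global and $\|\nabla u(t)\|_{L^2}$ tends to zero. If $p=2$, we also have $\|\nabla u(t)\|_{L^2}\le C\delta$ for $t\ge T_1$.

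{\rm(ii)} If the domain is a box and if, at time $T_1$, we have $k_1\le k_2\le1$ and
\[
\|\nabla\wt u\|_{L^2}+\|\omega-a\sin(k_1x_1)\sin(k_2x_2)\|_{L^2}\le\delta_0\quad\hbox{for some }|a|\le\delta_0,
\]
then $u(0)$ is $S$-good.}
\end{prop}

\pf{Proof of Proposition~\ref{planar}} We work for $t\ge T_1$. In case (i) we set $\theta=1$. In case (ii) we set $\theta=\max(1,k_2)$ and $\delta=\delta_0$. In both cases $\theta(t)\le e^{\delta_0(t-T_1)}$. Stacking at most $2\theta$ copies of a box in the direction $x_2$ gives a box whose sides are all at least $2\pi$. Hence, with absolute constants,
\begin{equation}\label{sobolev}
\|f\|_{L^4}\le C\theta\|f\|_{H^1}\quad\hbox{and}\quad\|f\|_{L^\infty}\le C\theta\|f\|_{H^2}.
\end{equation}
On a box, the second bound also holds for $|f|_0$.

Let $E=\|\nabla\wt u\|_{L^2}^2$ and $Z=\|\Delta\wt u\|_{L^2}^2$. The vertical period being $2\pi$, we have $\|\wt u\|^2_{L^2}\le E\le Z$. With $g=\overline{\wt u\cdot\nabla\wt u}$, the equations are
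\begin{gather}
\partial_t\wt u+(SDx+\overline u)\cdot\nabla\wt u+SD\wt u+\wt u\cdot\nabla\overline u+\wt u\cdot\nabla\wt u-g-\Delta\wt u=-\nabla\wt p,\label{eqosc}\\
\partial_t\omega+(SDx+\overline u)\cdot\nabla\omega-\Delta\omega=\partial_2g^1-\partial_1g^2.\label{eqvort}
\end{gather}
For any decomposition $\nabla w=G_1+G_2$, the $\dot H^1$ energy estimate on \eqref{eqosc} and \eqref{sobolev} give
\begin{equation}\label{H1}
\begin{gathered}
\dot E+2Z\le C\big(\delta_0+\|G_1\|_{L^\infty}+\theta^2\|G_2\|_{L^2}+\theta E^{\frac12}\big)Z,\\
\|g\|_{L^2}^2\le C\theta^2EZ .
\end{gathered}
\end{equation}
Let us write $\omega=\omega_1+\omega_2$, where $\omega_1$ solves \eqref{eqvort} with the same transport field and with zero right-hand side. Its value at time $T_1$ is $\omega(T_1)$ in case (i), and $a\sin(k_1x_1)\sin(k_2x_2)$ in case (ii). The Lebesgue norms of $\omega_1$ do not increase, and
\begin{equation}\label{om2}
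\frac d{dt}\|\omega_2\|_{L^2}^2+\|\nabla\omega_2\|_{L^2}^2\le\|g\|_{L^2}^2 .
\end{equation}
The same inequality holds for $\omega$.

\medskip\noindent\emph{The energy-enstrophy functional.} In case (i) we set $F=0$. In case (ii), let $\omega_{mn}$, for $m,n\ge1$, be the coefficients of $\omega$ on the $L^2$-normalized functions $\sin(mk_1x_1)\sin(nk_2x_2)$. These functions are transported by $SDx$. We define
\[
\lambda_{mn}=m^2k_1^2+n^2k_2^2,\qquad\kappa=\frac{k_1^2}{k_2^2},\qquad q_{mn}=\frac{\lambda_{11}}{\lambda_{mn}}=\frac{\kappa+1}{m^2\kappa+n^2},
\]
\[
F\eqdef\sum_{m,n}(1-q_{mn})\,\omega_{mn}^2=\|\omega\|_{L^2}^2-\lambda_{11}\|w\|_{L^2}^2 .
\]
As $q_{11}=1$, we have $F(T_1)\le\delta^2$. The function $\kappa$ is nonincreasing with values in $]0,1]$, and
\[
-\dot q_{mn}=|\dot\kappa|\,\frac{n^2-m^2}{(m^2\kappa+n^2)^2}\le\frac12|\dot\kappa|(1-q_{mn}).
\]
Indeed the fraction is nonpositive if $n=1$, while for $n\ge2$ it is at most $\frac14$ and $q_{mn}\le\frac12$. The term $w\cdot\nabla\omega$ is orthogonal to $\omega$ and to $\Delta^{-1}\omega$, so it does not contribute to $\dot F$. The coefficients $c_{mn}$ of the right-hand side of \eqref{eqvort} satisfy $\sum c_{mn}^2/\lambda_{mn}\le\|g\|_{L^2}^2$. We infer that
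\[
\dot F+\lambda_{11}F\le\tfrac12|\dot\kappa|F+\|g\|_{L^2}^2 .
\]
Since $\omega_2$ is odd in $x_1$ and $x_2$, we have $\|\nabla\omega_2\|_{L^2}^2\ge\lambda_{11}\|\omega_2\|_{L^2}^2$. Moreover $4\dot\theta\le\lambda_{11}\theta$ almost everywhere, because $\theta$ only grows when $k_2\ge1$, and at a rate at most $\delta_0$. As $\int_{T_1}^\infty|\dot\kappa|\,dt\le1$, we obtain
\begin{equation}\label{Fbound}
\theta^4\big(F+\|\omega_2\|_{L^2}^2\big)(t)\le C\delta^2+C\int_{T_1}^t\theta^4\|g\|_{L^2}^2\,dt'.
\end{equation}
By \eqref{om2}, this also holds in case (i).

\medskip\noindent\emph{The gradient of the planar part.} Let $\Theta\eqdef\theta E^{\frac12}+\theta^2(F^{\frac12}+\|\omega_2\|_{L^2})$. We claim that the decomposition of $\nabla w$ can be chosen so that
\begin{equation}\label{G12}
\|G_1\|_{L^\infty}+\theta^2\|G_2\|_{L^2}\le C(\delta+\Theta).
\end{equation}
We have $\nabla w=A\omega$, where $A$ is a Fourier multiplier which is homogeneous of degree zero and smooth off the origin. In case (i), the claim follows from $\|A\omega_1\|_{L^p}\le C\delta$ and the embedding of $L^p$ into $L^2+L^\infty$.

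In case (ii), let $\varphi$ be a radial test function on $\R^2\setminus\{0\}$, equal to one for $1\le|\xi|\le2$, and let $\Pi$ be the multiplier with symbol $\varphi(\xi/\sqrt{\lambda_{11}})$. We take
\[
G_1=A\Pi\omega_1\quad\hbox{and}\quad G_2=A\Pi\omega_2+A({\rm Id}-\Pi)\omega .
\]
The kernel of $A\Pi$ on $\R^2$ has a fixed $L^1$ norm, so $\|G_1\|_{L^\infty}\le C|a|$. On the spectrum of $({\rm Id}-\Pi)\omega$ we have $q_{mn}\le\frac14$, so $\|G_2\|_{L^2}\le C(\|\omega_2\|_{L^2}+F^{\frac12})$. This proves \eqref{G12}.

\medskip\noindent\emph{Conclusion.} We have $\Theta(T_1)\le3\delta$. If $\delta_0$ is small enough, then as long as $\Theta\le\delta_0^{1/2}$, estimates \eqref{H1} and \eqref{G12} give $\dot E+E+\frac12Z\le0$. Thus
\begin{equation}\label{expE}
e^{t-T_1}E(t)+\frac12\int_{T_1}^te^{t'-T_1}Z\,dt'\le\delta^2\quad\hbox{and}\quad\int_{T_1}^te^{t'-T_1}\|g\|_{L^2}^2\,dt'\le C\delta^4 .
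\end{equation}
With \eqref{Fbound}, this yields $\Theta\le C\delta<\delta_0^{1/2}$. So these bounds hold on the whole life span. Then $\|\nabla u\|_{L^2}^2=E+\|\omega\|_{L^2}^2$ is bounded and $u$ is global. In case (i) with $p=2$, the bound is $C\delta^2$.

In case (i) it remains to see that $\omega$ tends to zero in $L^2$. Let us restart the decomposition $\omega=\omega_1+\omega_2$ at a late time. By \eqref{om2} and \eqref{expE}, $\omega_2$ then stays as small as we wish in $L^2$. The evolution of $\omega_1$ is a contraction in $L^1(\R^2)$ and in $L^2(\R^2)$. For data in $L^1\cap L^2$ it tends to zero in $L^2$, by the energy identity and Nash's inequality $\|f\|_{L^2}^2\le C\|f\|_{L^1}\|\nabla f\|_{L^2}$. By density, the same is true for all data in $L^2$.

In case (ii), inequality \eqref{om2} for $\omega$ and $4\dot\theta\le\lambda_{11}\theta$ give
\[
\frac d{dt}\big(\theta^2\|\omega\|_{L^2}^2\big)+\frac12\theta^2\|\nabla\omega\|_{L^2}^2\le\theta^2\|g\|_{L^2}^2 .
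\]
With \eqref{expE}, this shows that $\theta\|\Delta u\|_{L^2}$ is square integrable in time. The frequencies of $u$ have modulus at least $k_2(T_1)$. So $|u^\flat|_0$ is square integrable in time by \eqref{sobolev}, and $u(0)$ is good.\ef

\begin{col}\label{open}
{\sl Let $0<s<\delta_0$. Among the pairs $(S,u_0)$ with $S\in\cS_s$ and $u_0$ symmetric and divergence free in $H^\infty(\Sigma)$, those for which $u_0$ is $S$-good form an open set. If $S\in\cS_s$ and $\bu$ is an $S$-good path on $\Sigma$, then $\sup_\sigma\|\nabla u^\sigma(t)\|_{L^2}$ tends to zero.}
\end{col}

\pf{Proof of Corollary~\ref{open}} Given a good pair and $\eta\in\,]0,\delta_0/2]$, choose $T_1$ such that $\|\nabla u(T_1)\|_{L^2}<\eta$ and such that $S$ stays in a compact subset of $]0,\delta_0[$ after $T_1$. These conditions persist for nearby pairs. By Proposition~\ref{planar}(i), those pairs are good and satisfy $\|\nabla u(t)\|_{L^2}\le C\eta$ for $t\ge T_1$. The second assertion follows by compactness of $[0,1]$.\ef

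\section{A pulse of strain which prevents blow up}\label{spulse}

\begin{prop}\label{pulse}
{\sl Let $0<s<\delta_0$, and let $\bu$ be a path on $\Sigma$ whose solutions for the constant strain $s$ exist on $[0,T]$. There is $S^\sharp\in\cS_s$, with $S^\sharp\ge s$ on $\R^+$ and $S^\sharp=s$ on $[0,T]$, such that $\bu$ is $S^\sharp$-good.}
\end{prop}

\pf{Proof of Proposition~\ref{pulse}} All estimates below are uniform in $\sigma$. For $\ell\ge0$, let us define
\[
\cL_\ell f\eqdef\PP\big(e^{-\ell D}f(e^{-\ell D}\,\cdot\,)\big).
\]
The operator $\partial_\ell+Dx\cdot\nabla+D$ annihilates $e^{-\ell D}f(e^{-\ell D}x)$, and it maps gradients to gradients. Hence
\begin{equation}\label{Lell}
(\partial_\ell+Dx\cdot\nabla+D)\cL_\ell f\ \hbox{ is a gradient.}
\end{equation}
Moreover $\curl\cL_\ell f=e^{\ell D}(\curl f)(e^{-\ell D}\,\cdot\,)$. Let us prove that the fields $\cL_\ell u^\sigma(T)$ are $s$-good if $\ell$ is large.

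In the variables $y$, the vorticity of $u^\sigma$ solves a linear parabolic system whose coefficients are bounded on $[0,T]$ with all their space derivatives. Its initial value is compactly supported. By energy estimates with polynomial weights, $\zeta\eqdef\curl u^\sigma(T)$ is therefore bounded in the Schwartz class of $\Sigma$. By symmetry, $\zeta^i$ is odd in $x_j$ for $j\ne i$. So $|\wh\zeta^1(\xi)|\le C|\xi_2\xi_3|\langle\xi\rangle^{-6}$, and similarly for the other two components. With $\xi_\ell\eqdef(e^{-\ell}\xi_1,e^\ell\xi_2,\xi_3)$, we get, uniformly in $\ell\ge0$,
\[
|\wh{\cL_\ell u^\sigma(T)}(\xi_\ell)|=\frac{|e^{\ell D}\wh\zeta(\xi)|}{|\xi_\ell|}\le C\,\frac{e^\ell|\xi_2\xi_3|+e^{-\ell}|\xi_1\xi_3|+|\xi_1\xi_2|}{\langle\xi\rangle^6\,|\xi_\ell|}\le C\langle\xi\rangle^{-5}.
\]
Let $v$ be the solution of $(NS_s)$ with initial datum $\cL_\ell u^\sigma(T)$, and let $X_\ell(t)$ be the supremum over $\sigma$ of the norm of $\wh{v^\flat}(t)$ in $L^1\cap L^2(\R^2\times\Z)$. The map $\xi\mapsto\xi_\ell$ preserves the measure. So \eqref{duhamel} and \eqref{kernel} give, for $t\le1$,
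\[
X_\ell(t)\le C\big\|e^{-ct|\xi_\ell|^2}\langle\xi\rangle^{-5}\big\|_{L^1\cap L^2}+C\int_0^t(t-t')^{-\frac12}X_\ell(t')^2\,dt'.
\]
The first term is bounded. Hence $v$ exists and $X_\ell\le C$ on an interval $[0,t_0]$ which does not depend on $\ell$. For each $t>0$, the first term tends to zero as $\ell\to\infty$, by dominated convergence. By Fatou's lemma, $\limsup_\ell X_\ell$ then satisfies on $]0,t_0]$ the inequality of Lemma~\ref{gronwall} with $X_0=0$, so it vanishes. In particular $\|v(t_0/2)\|_{L^2}$ tends to zero. The energy estimate
\[
\frac12\frac d{dt}\|v\|_{L^2}^2+\|\nabla v\|_{L^2}^2\le s\|v\|_{L^2}^2
\]
then provides, if $\ell$ is large, a time in $[t_0/2,t_0]$ at which $\|\nabla v\|_{L^2}\le\delta_0/2$. By Proposition~\ref{planar}(i), we can thus fix $\ell$ so that all the fields $\cL_\ell u^\sigma(T)$ are $s$-good.

Now let $\phi\ge0$ be a test function on $]0,1[$ with integral one. For $0<\tau\le1$, let us set
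\[
S^\sharp(t)=s+\frac\ell\tau\,\phi\Big(\frac{t-T}\tau\Big),
\]
and let $\mu^\sharp$ be its primitive. On $[T,T+\tau]$, consider $V(t)=\cL_{\mu^\sharp(t)-\mu^\sharp(T)}u^\sigma(T)$. By \eqref{Lell}, it solves $(NS_{S^\sharp})$ with the error $V\cdot\nabla V-\Delta V$, which is bounded in each $H^N$ independently of $\tau$. Lemma~\ref{stab} shows that, for small $\tau$, the solution of $(NS_{S^\sharp})$ issued from $u_0^\sigma$ exists up to time $T+\tau$. Its value at that time tends to $\cL_\ell u^\sigma(T)$ in $H^\infty$ as $\tau\to0$, so it is $s$-good for small $\tau$ by Corollary~\ref{open}. Since $S^\sharp=s$ after $T+\tau$, the proposition follows.\ef

\section{Production of the strain by Taylor vortices}\label{staylor}

Let $S$ be a strain, let $a$ and $\beta$ be real numbers, and let $r$ be large. On the box with $r_1=re^\beta$ and $r_2=re^{-\beta}$, we define
\[
W_r\eqdef\nabla^\perp\psi_r,\qquad\psi_r(t,x)\eqdef\frac a{k_1^2+k_2^2}\exp\Big(-\int_0^t(k_1^2+k_2^2)\,dt'\Big)\sin(k_1x_1)\sin(k_2x_2).
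\]
The vorticity $\omega_r=(k_1^2+k_2^2)\psi_r$ satisfies $W_r\cdot\nabla\omega_r=0$ and $\partial_t\omega_r+SDx\cdot\nabla\omega_r=\Delta\omega_r$, and $W_r$ has mean zero. So $W_r$ is an exact symmetric solution of $(NS_S)$. On bounded time intervals, $\nabla W_r$ is bounded in each $W^{N,\infty}$ uniformly in $r$. Since $k_2/k_1=e^{2(\mu+\beta)}$, we have as $r\to\infty$
\begin{equation}\label{limitW}
\psi_r\to a\,h(\mu+\beta)\,x_1x_2,\quad W_r\to a\,h(\mu+\beta)\,Dx,\quad\hbox{with}\quad h(z)\eqdef\frac1{2\cosh 2z},
\end{equation}
locally uniformly in $(t,x)$, with all space derivatives. Seen from the origin, the vortex therefore changes the strain $S$ into
\[
\cT_{a,\beta}S\eqdef S+a\,h(\mu+\beta).
\]
In particular $\cT_{2s,0}\,0=s$.

\subsection{The strains which can be reached}

\begin{prop}\label{reach}
{\sl Let $s$ and $a_*$ be positive, and let $S^\sharp\in\cS_s$ satisfy $S^\sharp\ge s$. Then $S^\sharp$ is a uniform limit of strains obtained from the constant $s$ by finitely many maps $\cT_{a,\beta}$ with $|a|\le a_*$.}
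\end{prop}

\pf{Proof of Proposition~\ref{reach}} The map $S\mapsto h(\mu+\beta)$ is continuous from $\cS_s$ to the space $C_0(\R^+)$ of continuous functions vanishing at infinity. Indeed $\mu$ depends continuously on $S$ on bounded intervals, and $\mu(t)\ge st/2-C$ locally uniformly in $S$. So the closure $\cR$ in $\cS_s$ of the set of strains in question is invariant under the maps $\cT_{a,\beta}$ with $|a|\le a_*$. If $S\in\cR$ and $\phi=\sum_{j=1}^na_jh(\mu+\beta_j)$, then for small $\tau>0$
\begin{equation}\label{tangent}
S_\tau\eqdef\cT_{\tau a_n,\beta_n}\cdots\cT_{\tau a_1,\beta_1}S=S+\tau\phi+o(\tau)\quad\hbox{belongs to }\cR .
\end{equation}
The Fourier transform of $h$ has no real zero, so a finite measure which annihilates all the translates of $h$ vanishes. These translates therefore span a dense subspace of $C_0(\R^+)$. If $S\ge s/2$, then $\mu$ is a homeomorphism of $\R^+$, and the above functions $\phi$ are dense in $C_0(\R^+)$ as well.

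The set $\cR'=\{S\in\cR\ /\ S\ge s/2\}$ is complete and not empty. By Ekeland's variational principle~\cite{ekeland}, there is $S\in\cR'$ such that, in the uniform norm,
\begin{equation}\label{eke}
\|S'-S^\sharp\|\ge\|S-S^\sharp\|-\tfrac14\|S'-S\|\quad\hbox{for all }S'\in\cR'.
\end{equation}
Suppose that $\eta\eqdef\|S-S^\sharp\|$ is positive, and choose $\phi$ with $\|\phi-(S^\sharp-S)\|\le\frac14\min(s,\eta)$. By \eqref{tangent},
\[
S_\tau\ge(1-\tau)\frac s2+\tau s-\tau\frac s4-o(\tau)\ge\frac s2
\]
for small $\tau$, so that $S_\tau\in\cR'$. Moreover $\|S_\tau-S^\sharp\|\le\eta-\frac34\tau\eta+o(\tau)$ and $\|S_\tau-S\|\le\frac54\tau\eta+o(\tau)$. This contradicts \eqref{eke}. Hence $S^\sharp=S\in\cR$.\ef

\subsection{Replacing a part of the strain by a vortex}

From now on we fix a time $T$, a ball $B$, an integer $N_0$ and a number $a_*\in\,]0,\delta_0]$. We also fix a radial function $\chi_0\in C_c^\infty(\R^2)$, equal to one near the horizontal projection of $B$. For a path $\bu$, let
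\[
\cM(\bu)\eqdef\max\Big(a_*,\ \sup_\sigma\|\curl u_0^\sigma\|_{L^\infty}\Big).
\]

\begin{defi}
{\sl Let $\bu$ and $\bv$ be paths, possibly on different domains. Assume that the solution $u^1$ of $(NS_{S'})$ issued from $u_0^1$ and the solution $v^1$ of $(NS_S)$ issued from $v_0^1$ exist on $[0,T]$. We say that $(S,\bv)$ is an \emph{$\e$-substitute} for $(S',\bu)$ if $\cM(\bv)\le\cM(\bu)+\e$ and if the difference
\[
\big(S(t)Dx+v^1(t,x)\big)-\big(S'(t)Dx+u^1(t,x)\big)
\]
vanishes on $B$ at $t=0$ and has norm at most $\e$ in $C^{N_0}(B)$ for $0\le t\le T$. We use the same words when $\bv$ is replaced by a single field $v_0$.}
\end{defi}

This relation is transitive, provided one adds up the values of $\e$.

\begin{prop}\label{vortex}
{\sl Let $0<s<\delta_0$, $|a|\le a_*$ and $S'=\cT_{a,\beta}S$. Assume either that $S\in\cS_s$, or that $(S,a,\beta)=(0,2s,0)$. Let $\bu$ be an $S'$-good path on $\Sigma$, and let $\e>0$. For all large enough $r$, there is an $S$-good path $\bv$ on the above box such that $(S,\bv)$ is an $\e$-substitute for $(S',\bu)$.}
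\end{prop}

\pf{Proof of Proposition~\ref{vortex}} A compactly supported field on $\Sigma$ defines a field on the box, by periodization, as soon as $r$ is large. By \eqref{limitW}, the field
\[
z_r\eqdef\nabla^\perp\Big(\chi_0(x_h)\big(\psi_r(0,x)-a\,h(\beta)x_1x_2\big)\Big)
\]
has a fixed compact support and tends to zero with all its derivatives. On $B$ we have $W_r(0)-z_r=(S'(0)-S(0))Dx$.

Let $\alpha_1$ and $\alpha_2$ be smooth nondecreasing maps of $[0,1]$ onto itself, with $\alpha_1=1$ on $[\frac12,1]$ and $\alpha_2=0$ on $[0,\frac12]$. We define the path
\[
v_0^\sigma\eqdef\alpha_1(\sigma)W_r(0)+u_0^{\alpha_2(\sigma)}-\alpha_2(\sigma)z_r .
\]
The required equality on $B$ holds. The vorticity of $W_r(0)$ is bounded by $a_*$, and it tends to zero on the support of the other two terms. So $\cM(\bv)\le\cM(\bu)+\e$ for large $r$.

In both cases $S'\in\cS_s$. By Corollary~\ref{open}, we can fix $T_1\ge T$, independently of $r$, such that
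\[
\sup_\sigma\|\nabla u^\sigma(T_1)\|_{L^2}\le\frac{\delta_0}4,\qquad\mu(T_1)+\beta\ge0,\qquad0\le S\le\delta_0\ \hbox{ on }[T_1,+\infty[ .
\]
For large $r$ we have $k_1(T_1)\le k_2(T_1)\le1$. If $\sigma\le\frac12$, the solution issued from $v_0^\sigma$ is $\alpha_1(\sigma)W_r$, and $v_0^\sigma$ is good by Proposition~\ref{planar}(ii).

Let now $\sigma\ge\frac12$ and $N=N_0+3$. For $\eta\in\,]0,1]$, let $V$ and $f$ be associated by Lemma~\ref{compact} with the solution $u^{\alpha_2(\sigma)}$ of $(NS_{S'})$ on $[0,T_1]$. For large $r$, the field $W_r+V$ solves $(NS_S)$ on the box, with an error which is the periodization of
\[
f+\big(W_r-(S'-S)Dx\big)\cdot\nabla V+V\cdot\nabla\big(W_r-(S'-S)Dx\big).
\]
By \eqref{limitW}, the last two terms tend to zero in $H^N$ as $r\to\infty$, for fixed $\eta$. The norm of $\nabla(W_r+V)$ in $W^{N,\infty}$ is bounded independently of $r$, $\eta$ and $\sigma$. If $\eta$ is small and then $r$ is large, Lemma~\ref{stab} shows that $v^\sigma$ exists on $[0,T_1]$ and that
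\[
\sup_{[0,T_1]}\|v^\sigma-W_r-V\|_{H^N}\le C\eta,
\]
with $C$ independent of $r$, $\eta$ and $\sigma$. Together with \eqref{limitW}, this gives the required estimate on $[0,T]\times B$. It also gives $\|\nabla(v^\sigma-W_r)(T_1)\|_{L^2}\le\delta_0/2$ for small $\eta$. So $v_0^\sigma$ is good by Proposition~\ref{planar}(ii).\ef

\section{From periodic data to compactly supported data}\label{sloc}

In this section we prove the following result.

\begin{prop}\label{loc}
{\sl Let $\bv$ be an $S$-good path on a box, and let $\e>0$.

{\rm(i)} If $S\in\cS_s$ with $0<s<\delta_0$, there is an $S$-good path $\bu$ on $\Sigma$ such that $(S,\bu)$ is an $\e$-substitute for $(S,\bv)$.

{\rm(ii)} If $S=0$, there is $u_0\in\cG\cap C_c^\infty(\R^3)$ such that $(0,u_0)$ is an $\e$-substitute for $(0,\bv)$.}
\end{prop}

We work in the variables $y$ and drop the sign $\flat$. Constants may now depend on $S$, on the box and on $\bv$. We set $d=2$ and $\gamma=\frac14$ in case (i), and $d=3$ and $\gamma=\frac14k_2^2$ in case (ii). In both cases, since $\delta_0\le10^{-2}$,
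\begin{equation}\label{Gamma}
\Gamma(t)/\Gamma(t')\le Ce^{(t-t')/100}\quad\hbox{for }t\ge t'.
\end{equation}

\subsection{The modulated solution}

\begin{lemma}\label{decay}
{\sl For all $j$ and $N$, we have $\sup_\sigma|\partial_\sigma^jv^\sigma(t)|_N\le C_{j,N}\,e^{-2\gamma t}$.}
\end{lemma}

\pf{Proof of Lemma~\ref{decay}} On the spectrum of a symmetric divergence free field, we have $\xi_3\ne0$ or $\xi_2\ne0$. Hence $|\xi(t)|\ge\min(1,k_2(t))$. This quantity is bounded from below, and in case (i) it equals one for large $t$. By \eqref{kernel} and \eqref{Gamma}, such frequencies satisfy
\begin{equation}\label{kernel2}
K(t,t',\xi)\le Ce^{-2\gamma(t-t')},\qquad|\xi(t')|K(t,t',\xi)\le C\varpi(t-t')e^{-2\gamma(t-t')}.
\end{equation}
Since $|v\otimes v|_N\le C_N|v|_0|v|_N$, the function $X_N(t)=e^{2\gamma(t-t_0)}|v^\sigma(t)|_N$ satisfies, by \eqref{duhamel},
\[
X_N(t)\le C|v^\sigma(t_0)|_N+C_N\int_{t_0}^t\varpi(t-t')\,|v^\sigma(t')|_0\,X_N(t')\,dt',
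\]
with constants independent of $t_0$. For $N=0$, a continuity argument shows that $X_0\le2C|v^\sigma(t_0)|_0$ on $[t_0,+\infty[$ as soon as $|v^\sigma(t_0)|_0$ is less than a fixed constant. As the path is good, each $\sigma$ has such a time $t_0$, which is also suitable for nearby values of $\sigma$. By compactness we get the result for $j=N=0$. Lemma~\ref{gronwall} then gives it for $j=0$ and all $N$.

Finally $\partial_\sigma^jv^\sigma$ is symmetric and solves the linearized system. The source term is $\dive_t$ of a sum of products of two derivatives of lower order in $\sigma$, and these products are $O(e^{-4\gamma t})$ by induction. We conclude by \eqref{duhamel}, \eqref{kernel2} and Lemma~\ref{gronwall}.\ef

Let $\chi\in C_c^\infty(\R^d;[0,1])$ be radial and equal to one near the origin. For $\sigma\in[0,1]$ and $Y\in\R^d$, we define
\[
U(t,Y,y)\eqdef v^{\sigma\chi(Y)}(t,y)\quad\hbox{and}\quad\Psi\eqdef\curl_t(-\Delta_t)^{-1}U,
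\]
where the operators act on $y$. Let $P(t,Y,y)$ be the corresponding pressure, with mean zero in $y$. Since $v_0^0=0$, these functions have a fixed compact support in $Y$. For a function $G(Y,y)$ and $\rho\ge1$, let us write
\[
[G](y)\eqdef G(y_h/\rho,y)\ \hbox{ if }d=2,\qquad[G](y)\eqdef G(y/\rho,y)\ \hbox{ if }d=3.
\]
This is a compactly supported function on $\Sigma$ or on $\R^3$. Our approximate solution is
\[
V\eqdef\curl_t[\Psi]=[U]+\rho^{-1}[U_1].
\]
For each $Y$, the pair $(U,P)$ solves \eqref{moving}. By the chain rule, $V$ thus solves \eqref{moving} with the pressure $[P]$ and with an error
\[
f=\rho^{-1}[F_1]+\rho^{-2}[F_2]+\rho^{-3}[F_3],
\]
where $U_1$ and the $F_j$ do not depend on $\rho$.

Let us estimate these profiles. By \eqref{pressure} and the lower bound on $|\xi(t)|$, the functions $\Psi$ and $P$ are obtained from $U$ and $U\otimes U$ by multipliers which are bounded uniformly in time. The time derivative of the multiplier defining $\Psi$ is also bounded. Each $\nabla_t$, acting on $y$ or on $Y$, costs at most a factor $\Gamma$. By the equation, $\partial_t$ costs at most $\Gamma^2$. Lemma~\ref{decay} therefore bounds all the derivatives in $(Y,y)$ of $U$, $U_1$ and the $F_j$ by $C\Gamma^3e^{-2\gamma t}\le Ce^{-\gamma t}$, uniformly in $\sigma$.

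We fix $N=N_0+1$ and set, for $2\le p\le\infty$,
\[
\|g\|_{(p)}\eqdef\|\langle\xi\rangle^N\wh g\|_{L^{p'}} .
\]
This norm controls that of $W^{N,p}$, and $\|g_1g_2\|_{(p)}\le C\|g_1\|_{(\infty)}\|g_2\|_{(p)}$. Expanding $G$ in a Fourier series in $y$, we see that $\|[G]\|_{(p)}$ is bounded by $C\rho^{d/p}$ times the supremum of finitely many derivatives of $G$. Hence
\begin{equation}\label{Vf}
\|V(t)\|_{(p)}+\rho\|f(t)\|_{(p)}\le C\rho^{\frac dp}e^{-\gamma t}.
\end{equation}

In case (i), we define the path $\bu$ by $u_0^\sigma=V(0)$. These fields are symmetric because $\chi$ is radial. In case (ii), we take $\sigma=1$ and
\[
u_0=V(0)+\rho^{-1}b(\cdot/\rho),
\]
where $b\in C_c^\infty(\R^3\setminus\{0\})$ is divergence free and will be chosen below, independently of $\rho$. In both cases we write the corresponding solution as $u=V+R$, so that
\begin{equation}\label{eqR}
\partial_tR+SDR-\Delta_tR+\nabla_tq=-f-\dive_t(V\otimes R+R\otimes V+R\otimes R).
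\end{equation}
Let $t_\rho\eqdef2\gamma^{-1}\log\rho$. Then $e^{-\gamma t_\rho}=\rho^{-2}$ and $\Gamma(t_\rho)\le C\rho^{\frac1{10}}$ (recall that $\Gamma=1$ in case (ii)). By \eqref{duhamel}, \eqref{kernel} and \eqref{Vf}, the function $X=\|R\|_{(p)}/\Gamma$ satisfies
\[
X(t)\le C\rho^{\frac dp-1}+C\int_0^t\varpi(t-t')\big(e^{-\gamma t'}+\|R(t')\|_{(\infty)}\big)X(t')\,dt'.
\]
As long as $t\le t_\rho$ and $\|R\|_{(\infty)}\le\rho^{-\frac12}$, Lemma~\ref{gronwall} applies with $M$ independent of $\rho$, and yields
\begin{equation}\label{Rbound}
\|R(t)\|_{(p)}\le C\rho^{\frac dp-1}\Gamma(t).
\end{equation}
For $p=\infty$ and $\rho$ large, this improves the assumed bound. So $u$ exists and \eqref{Rbound} holds on $[0,t_\rho]$.

For $\sigma=1$ and $\rho$ large, $V$ equals $v^1$ on any given compact set, and $R(0)$ vanishes on $B$. For all $\sigma$, we have $\curl u(0)=[\curl_yU(0)]+O(\rho^{-1})$ in $L^\infty$. With \eqref{Rbound} for $p=\infty$, this shows that we have an $\e$-substitute for $(S,\bv)$ if $\rho$ is large. It remains to continue the solution after $t_\rho$.

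\subsection{The case of the slab}

We check the assumption of Proposition~\ref{planar}(i) at time $T_1=t_\rho$, with $p=4$. By \eqref{Vf} and \eqref{Rbound},
\[
\|\nabla_tu(t_\rho)\|_{L^4}\le C\Gamma(t_\rho)^2\rho^{-\frac12}\le C\rho^{-\frac3{10}}.
\]
For $\xi_3\ne0$, the bounds \eqref{kernel2} hold. Let us apply \eqref{duhamel} to \eqref{eqR} at those frequencies only. Using $R(0)=0$, together with \eqref{Vf} and \eqref{Rbound} for $p=2$ and $p=\infty$, we get for $t\le t_\rho$
\[
\|\wt R(t)\|_{(2)}\le C\Gamma(t)^2\int_0^t\varpi(t-t')e^{-2\gamma(t-t')}\big(e^{-\gamma t'}+\rho^{-1}\big)dt'\le C\Gamma(t)^2\big(e^{-\gamma t}+\rho^{-1}\big).
\]
As $\|V(t_\rho)\|_{(2)}\le C\rho^{-1}$, we infer that $\|\nabla_t\wt u(t_\rho)\|_{L^2}\le C\rho^{-\frac7{10}}$. These bounds are uniform in $\sigma$, and $0\le S\le\delta_0$ after $t_\rho$ if $\rho$ is large. So the path $\bu$ is good, and (i) is proved.

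\subsection{The case of the whole space}

Here $S=0$. We use Kato's theorem~\cite{kato}: there is $c_0>0$ such that a divergence free field in $H^\infty(\R^3)$ whose $L^3$ norm is at most $c_0$ belongs to $\cG$. Estimate \eqref{Rbound} only shows that $R$ is bounded in $L^3$. Indeed the oscillations create a mean flow at scale $\rho$ which need not be small, by the mechanism at work in~\cite{cg,bp}. The role of $b$ is to cancel it.

Let $\langle F_1\rangle(t,Y)$ be the mean of $F_1$ in $y$, and let $\Phi\eqdef\int_0^\infty\langle F_1\rangle\,dt$. We choose $b$ such that
\[
\|b-\PP\Phi\|_{L^3}\le c_0/2 .
\]
This is possible for the following reason. The curls of test fields $\phi$ are dense among the divergence free fields of $L^3$. Moreover $\curl\big(\chi(\cdot/\eta)(\phi-\phi(0))\big)$ equals $\curl\phi$ near the origin, and tends to zero in $L^3$ with $\eta$.

We can write $F_1-\langle F_1\rangle=\dive_yG$, where $G$ satisfies the same bounds as $F_1$. Since $[\dive_yG]=\dive[G]-\rho^{-1}[\dive_YG]$, equation \eqref{eqR} becomes
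\[
\partial_tR-\Delta R=-\rho^{-1}\PP[\langle F_1\rangle]+\PP\dive H+\PP f',
\]
where, by \eqref{Vf} and \eqref{Rbound},
\[
\|H(t)\|_{L^3}\le C(e^{-\gamma t}+\rho^{-1})\quad\hbox{and}\quad\|f'(t)\|_{L^3}\le C\rho^{-1}e^{-\gamma t}.
\]
The operator $e^{t\Delta}\PP\dive$ has norm $O(t^{-\frac12})$ on $L^3$. So the contribution of $H$ and $f'$ to $\|R(t_\rho)\|_{L^3}$ is at most
\[
C\int_0^{t_\rho}(t_\rho-t)^{-\frac12}\big(e^{-\gamma t}+\rho^{-1}\big)dt+C\rho^{-1}\le C\big(t_\rho^{-\frac12}+\rho^{-1}t_\rho^{\frac12}\big),
\]
which tends to zero. By the scale invariance of $L^3$, the contribution of $R(0)$ and $\langle F_1\rangle$ has norm
\[
\Big\|e^{\rho^{-2}t_\rho\Delta}b-\int_0^{t_\rho}e^{\rho^{-2}(t_\rho-t)\Delta}\,\PP\langle F_1\rangle(t)\,dt\Big\|_{L^3}.
\]
This tends to $\|b-\PP\Phi\|_{L^3}$ by dominated convergence, because $\rho^{-2}t_\rho\to0$. Finally $\|V(t_\rho)\|_{L^3}\le C\rho^{-1}$. So $\|u(t_\rho)\|_{L^3}\le c_0$ for large $\rho$, and $u_0$ belongs to $\cG$. Proposition~\ref{loc} is proved.\ef

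\section{End of the proof of Theorems~\ref{thext} and~\ref{thmain}}\label{send}

Let $\chi_1$ be a test function on $\R^3$ equal to one near $B$. If $f$ is smooth and divergence free, the field
\[
\mathcal Cf\eqdef\curl\Big(\chi_1(x)\int_0^1f(\tau x)\times\tau x\,d\tau\Big)
\]
is smooth, divergence free, compactly supported and equal to $f$ on $B$. Theorem~\ref{thext} therefore follows from Theorem~\ref{thmain} applied to $\mathcal Cu_0$. Let us prove Theorem~\ref{thmain}.

\subsection{Reduction to a path on the slab}

Let $f_n$ be divergence free test fields tending to $u_0$ in $H^\infty$. The test fields $f_n+\mathcal C(u_0-f_n)$ equal $u_0$ on $B$, and they also tend to $u_0$ in $H^\infty$. By continuous dependence, we may thus assume that $u_0$ has compact support.

For $0<\lambda\le1$, the life span of $\lambda u_0(\lambda\,\cdot)$ is $\lambda^{-2}T^\star(u_0)>T$. The life span of any datum $f$ is at least $c\|f\|_{L^\infty}^{-2}$. So if $\lambda_0$ is small, the life span of $\alpha\lambda_0u_0(\lambda_0\,\cdot)$ exceeds $T$ for all $\alpha\in[0,1]$. Let first $\alpha$ go from $0$ to $1$, and then $\lambda$ from $\lambda_0$ to $1$. We obtain a smooth family $(g^\sigma)_{\sigma\in[0,1]}$ of data with a common compact support, which joins $0$ to $u_0$. All their life spans exceed $T$, and $\|\curl g^\sigma\|_{L^\infty}\le\|\curl u_0\|_{L^\infty}$.

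For a compactly supported field $g$ and a large integer $L_0$, let
\[
\mathcal Eg(x)\eqdef\sum_JJ\,g\big(Jx-(L_0,L_0,L_0)\big),
\]
the sum being over the eight reflections. We regard $\mathcal Eg$ as a symmetric field on $\R^2\times(\R/2\pi L_0\Z)$. Its eight terms have disjoint supports if $L_0$ is large.

Let $V^\sigma$ be the approximate solutions associated with $g^\sigma$ by Lemma~\ref{compact}, with $S=0$ and $N=N_0+3$. For large $L_0$, the field $\mathcal EV^\sigma$ solves $(NS)$ with an error $O(\eta)$ in $H^N$. We choose $\eta$ small and then $L_0$ large. By Lemma~\ref{stab}, the solutions issued from $\mathcal Eg^\sigma$ exist on $[0,T]$. On the ball $B+(L_0,L_0,L_0)$, the one with $\sigma=1$ is as close as we wish in $C^{N_0}$ to the translate of $u$, and equal to it at $t=0$. Moreover $\|\curl\mathcal Eg^\sigma\|_{L^\infty}\le\|\curl u_0\|_{L^\infty}$.

We now fix $L_0$ and apply the scaling $u\mapsto L_0u(L_0^2t,L_0x)$, which brings the vertical period to $2\pi$. The system $(NS)$ is invariant under scaling and translations, and $\e$ is arbitrary. After renaming $T$, $B$ and $\e$, it is therefore enough to prove the following statement, in which $a_*=\min(\e,\delta_0)$.

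\medskip\noindent{\sl Let $\bu$ be a path on $\Sigma$ whose solutions of $(NS)$ exist on $[0,T]$. Then $(0,\bu)$ has a $4\e$-substitute $(0,v_0)$ with $v_0\in\cG\cap C_c^\infty(\R^3)$. It also has one with $v_0$ $2\pi r$-periodic in the three variables, for some integer $r$, and generating a global smooth solution.}

\subsection{The induction on the scales}

The field $z\eqdef\nabla^\perp(\chi_0(x_h)x_1x_2)$ is symmetric, compactly supported in $\Sigma$, and equal to $Dx$ on $B$. For $c\in\R$, let $\bu[c]$ be the path $(u_0^\sigma-\sigma cz)_{\sigma\in[0,1]}$. By continuous dependence, we can fix $s\in\,]0,a_*/2]$ so small that the solutions of $(NS_s)$ issued from $\bu[s]$ exist on $[0,T]$, and that $(s,\bu[s])$ is an $\e$-substitute for $(0,\bu)$.

Proposition~\ref{pulse} provides a strain $S^\sharp\ge s$, equal to $s$ on $[0,T]$, for which $\bu[s]$ is good. By Proposition~\ref{reach}, there is a finite sequence
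\[
S_0=0,\qquad S_1=\cT_{2s,0}S_0=s,\qquad S_{j+1}=\cT_{a_j,\beta_j}S_j\quad(1\le j<n),
\]
with $|a_j|\le a_*$ and with $S_n$ as close to $S^\sharp$ as we wish. We use Corollary~\ref{open}, the compactness of the path, and continuous dependence on $[0,T]$. They allow us to choose this sequence so that $\bu_n\eqdef\bu[S_n(0)]$ is $S_n$-good, and so that $(S_n,\bu_n)$ is a $2\e$-substitute for $(0,\bu)$.

The integer $n$ is now fixed, and we remove the strain in $n$ steps. Suppose that $1\le j<n$ and that $\bu_{j+1}$ is an $S_{j+1}$-good path on $\Sigma$. Proposition~\ref{vortex} replaces it by an $S_j$-good path on a box. Proposition~\ref{loc}(i) replaces the latter by an $S_j$-good path $\bu_j$ on $\Sigma$. Using both with $\e/n$ in place of $\e$, we find that $(S_j,\bu_j)$ is a $(2\e/n)$-substitute for $(S_{j+1},\bu_{j+1})$.

We arrive in this way at an $s$-good path $\bu_1$ on $\Sigma$. Let us apply Proposition~\ref{vortex} once more, with $(S,a,\beta)=(0,2s,0)$ and with $r$ an integer. We get a path of $2\pi r$-periodic data which is good for the unstrained system $(NS)$. Its end point is the required periodic datum. Finally, Proposition~\ref{loc}(ii) turns this path into a field $v_0\in\cG\cap C_c^\infty(\R^3)$. If these last two steps are also taken with $\e/n$, the errors add up to at most $4\e$. Theorems~\ref{thmain} and~\ref{thext} are proved.\ef

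\end{document}
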